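# A proof of Babai's conjecture on the automorphism groups of strongly regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a strongly regular graph on $n$ vertices has at most $n^{O(\log n)}$ automorphisms, unless it or its complement is a disjoint union of cliques, a triangular graph or a lattice graph. This proves a conjecture of Babai, and the bound is best possible up to the constant in the exponent. The best previous bound was $\exp(\widetilde O(n^{9/37}))$. We obtain the same bound for symmetric designs.

## 1. Introduction

How symmetric can a strongly regular graph be? When the group is primitive and of small rank, one can hope for a list. The rank three graphs are known [5], and Allen [1] has recently classified the strongly regular graphs with a non-affine primitive group of rank four. We consider the question with no assumption on the group, not even transitivity.

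A strongly regular graph is *trivial* if it or its complement is a disjoint union of cliques. It is *graphic* if it or its complement is the line graph of $K_m$ or $K_{m,m}$. These graphs have $\exp(\Omega(\sqrt n\log n))$ automorphisms. Babai [3] conjectured that every other strongly regular graph has at most $\exp((\log n)^C)$ automorphisms, for an absolute constant $C$.

For non-trivial, non-graphic graphs, the following upper bounds were known:

- $\exp(\widetilde O(n^{1/2}))$, due to Babai [2];
- $\exp(\widetilde O(n^{1/3}))$, due to Spielman [18];
- $\exp(\widetilde O(n^{9/37}))$, due to Chen, Sun and Teng (see [19, §1] and [10, §1.3]).

Here $\widetilde O$ hides powers of $\log n$. Babai [3] proved the conjecture when the automorphism group is primitive. It was also known for the geometric families arising from nets [15] and Steiner designs [4, 7].

We prove the conjecture with the optimal value of the exponent. Logarithms are to base 2, and all implied constants are absolute.

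**Theorem 1.** *There is a constant $C$ such that every non-trivial, non-graphic strongly regular graph $\Gamma$ on $n$ vertices satisfies*
$$|\mathrm{Aut}(\Gamma)|\le n^{C\log n}.$$

This is sharp up to the value of $C$. The symplectic graph on the $n=2^{2d}-1$ nonzero vectors of $\mathbb F_2^{2d}$ admits the group $\mathrm{Sp}_{2d}(2)$, whose order exceeds $2^{2d^2}>n^{(\log n)/2}$.

**Theorem 2.** *A symmetric $2$-$(v,k,\lambda)$ design with $2\le k\le v-2$ has at most $v^{O(\log v)}$ automorphisms.*

**Outline.** Section 3 reduces the problem to nilpotent groups of automorphisms. Section 4 introduces the *defect* of a tuple of vertices, which measures how far a group is from acting independently on them. A very large group has a large subgroup for which random triples have almost no defect. Sections 5 and 6 show that strong regularity forces random triples to have substantial defect, outside one range of parameters. In that range the graph comes from a net or a Steiner design (Section 7).

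The classification of finite simple groups is used only through (Q3) below. The bound for solvable groups of automorphisms does not depend on it.

## 2. Notation and quoted results

We write $V$ for the vertex set of a graph $\Gamma$, $\Gamma(y)$ for the set of neighbours of $y$, $A$ for the adjacency matrix, and $J$ for the all-ones matrix.

A non-trivial strongly regular graph with parameters $(n,k,\lambda,\mu)$ has $\mu\ge1$. Its eigenvalues are $k$, $r$ and $-s$, with $r>0$ and $s>1$. They satisfy
$$A^2=(r-s)A+rsI+\mu J,\qquad r-s=\lambda-\mu,\qquad k=rs+\mu,\qquad \mu n=(k-r)(k+s).\tag{1}$$
If $\lambda>\mu$, then $r$ and $s$ are integers. The multiplicity $f$ of $r$ satisfies the absolute bound $n\le f(f+3)/2$. See [5] for these facts.

The *minimal degree* of a permutation group is the least number of points moved by a non-identity element. We use the following results.

**(Q1)** (Babai [3].) The automorphism group of a non-trivial, non-graphic strongly regular graph on $n\ge29$ vertices has minimal degree at least $n/8$.

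**(Q2)** (Wielandt; see [8, Theorem 5.5A].) If $G\le S_n$ has minimal degree at least $n/8$, and the alternating group $A_m$ is a quotient of a subgroup of $G$, then $m=O(\log n)$.

**(Q3)** (Cameron [6], Maróti [13].) A primitive group of degree $d$ has order less than $d^{1+\log d}$, or is one of four Mathieu groups, or lies between $A_m^j$ and $S_m\wr S_j$ with $d=\binom ml^j$ and $1\le l<m$.

**(Q4)** (Pálfy, Wolf; see [12, §3].) A finite solvable group $S$ with Fitting subgroup $F(S)$ satisfies $|S|\le |F(S)|^{13/4}$.

**(Q5)** (Metsch [14]; see [11, §2] for this formulation.) Let $\Gamma$ be a non-trivial strongly regular graph, and let $\sigma$ be a positive integer with
$$(\sigma+1)(\lambda+1)-k>(\mu-1)\tbinom{\sigma+1}2,\qquad \lambda+1>(\mu-1)(2\sigma-1).$$
Call a maximal clique a *line* if it has at least $\lambda+2-(\mu-1)(\sigma-1)$ vertices. Then every edge lies in exactly one line, and every vertex lies on at most $\sigma$ lines.

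**(Q6)** (Neumaier [16, Theorem 4.5].) Consider a partial geometry with $K$ points on each line and $s$ lines through each point, in which a point off a line is collinear with $\alpha$ points of that line. If $1\le\alpha\le s-2$, then $K-1\le(s-\alpha)^2(2\alpha-1)$.

**(Q7)** (Babai–Wilmes [4], Chen–Sun–Teng [7].) A Steiner 2-design with $n>1$ blocks, of size at least 3, has at most $n^{O(\log n)}$ automorphisms.

## 3. Reduction to nilpotent groups

**Proposition 3.** *Let $G\le S_n$ have minimal degree at least $n/8$. Then $G$ has a solvable subgroup of index at most $n^{O(\log n)}$. Consequently $G$ has a nilpotent subgroup $N$ with*
$$|G|\le n^{O(\log n)}\,|N|^{13/4}.$$

*Proof.* Fix a composition series $G=G_0\rhd G_1\rhd\dots\rhd G_l=1$, and put $T_i=G_i/G_{i+1}$. Let $\mathcal I$ be the set of indices $i$ for which $T_i$ is nonabelian. For $i\in\mathcal I$, let $K_i$ be minimal among the subnormal subgroups of $G_i$ that are not contained in $G_{i+1}$. (Such subgroups are a classical tool of Wielandt.) Since $T_i$ is simple, $K_i$ maps onto $T_i$.

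*Claim.* If $R\trianglelefteq H\le G$, then
$$\prod_{i\in\mathcal I:\ K_i\le H,\ K_i\not\le R}|T_i|\ \le\ |H:R|.\tag{2}$$

Let $i$ occur in this product. Then $H\cap G_i$ maps onto $T_i$. The image of its normal subgroup $R\cap G_i$ is therefore trivial or all of $T_i$.

Suppose the image is $T_i$. Put $C_0=R\cap G_i$ and $C_{j+1}=[C_j,K_i]$. Each $C_j$ lies in $R$, and each maps onto $T_i$ because $T_i$ is perfect. Take a chain $G_i=U_0\trianglerighteq U_1\trianglerighteq\dots\trianglerighteq U_e=K_i$. By induction $C_j\le U_j$, so $C_e\le R\cap K_i$. Thus $R\cap K_i$ is a proper normal subgroup of $K_i$ that is not contained in $G_{i+1}$. This contradicts the choice of $K_i$.

So the image of $R\cap G_i$ in $T_i$ is trivial. The order of any subgroup $H\le G$ is the product, over all $i$, of the orders of the images of $H\cap G_i$ in $T_i$. Comparing these products for $H$ and $R$ proves the claim.

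Now let $x$ be a point, and choose a maximal chain of subgroups $G=H_0>H_1>\dots>H_u$ ending at the stabiliser of $x$. Put $d_j=|H_j:H_{j+1}|$, so that $\prod_j d_j\le n$. Let $R_j$ be the core of $H_{j+1}$ in $H_j$. Then $H_j/R_j$ is primitive of degree $d_j$. A group in the last case of (Q3) has order at most $d^{m+\log d}$, and in our situation $m=O(\log n)$ by (Q2). Hence in all cases
$$|H_j:R_j|\le d_j^{O(\log n)}.$$

If $K_i$ moves $x$, there is a $j$ with $K_i\le H_j$ and $K_i\not\le H_{j+1}$. In particular $K_i\not\le R_j$. So (2) gives
$$\sum_{i\in\mathcal I:\ K_i\text{ moves }x}\log|T_i|\ \le\ \sum_j\log|H_j:R_j|=O(\log^2n).$$
Each $K_i$ moves at least $n/8$ points. Averaging over $x$, we obtain
$$\sum_{i\in\mathcal I}\log|T_i|=O(\log^2n).\tag{3}$$

Finally, every finite group $X$ has a solvable subgroup of order at least $a(X)$, the product of the orders of its abelian composition factors. To see this, use induction on $|X|$, and let $Y$ be a minimal normal subgroup.

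- If $Y$ is abelian, take the preimage of a suitable solvable subgroup of $X/Y$.
- If $Y$ is nonabelian, let $X'<X$ be the normaliser of a non-trivial Sylow subgroup of $Y$. By the Frattini argument, $X'$ maps onto $X/Y$. Hence $a(X')\ge a(X/Y)=a(X)$, and we apply induction to $X'$.

Together with (3), this gives a solvable subgroup $S\le G$ of index at most $n^{O(\log n)}$. By (Q4) we may take $N=F(S)$. ∎

## 4. The defect of a tuple

Let $H$ be a permutation group on a set $V$ of size $n$. Write $O_x$ for the orbit of $x$, and $q_x=|O_x|$. Define the *defect*
$$\Delta_H(x_1,\dots,x_t)=\frac{q_{x_1}\cdots q_{x_t}}{|H:H_{x_1}\cap\dots\cap H_{x_t}|}.$$
Then
$$\Delta_H(x,z,w)\ \ge\ \Delta_H(x,z)=\frac{|H|}{|H_xH_z|}=\frac{q_z}{|z^{H_x}|}\ \ge\ 1.\tag{4}$$

If $H$ is a $p$-group, then $\Delta_H(x,z)$ is a power of $p$. Taking the product over the Sylow subgroups, we see that $\Delta_H(x,z)$ is an integer whenever $H$ is nilpotent. Hence
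$$H\text{ nilpotent and }H_xH_z\ne H\quad\Longrightarrow\quad\Delta_H(x,z)\ge2.\tag{5}$$

Let $\delta(H)$ be the average of $\log\Delta_H(x,z,w)$ over $(x,z,w)\in V^3$. The next lemma is a group version of the chain-rule argument used in correlation rounding [17].

**Lemma 4.** *Let $G\le\mathrm{Sym}(V)$ and $\gamma>0$. Suppose that $\delta(H)\ge\gamma$ for every subgroup $H\le G$ with $|H|>n$. Then $|G|\le n^{1+3(\log n)/\gamma}$.*

*Proof.* Choose $x_1,x_2,\dots$ independently and uniformly from $V$. Let $G^{(t)}$ be the pointwise stabiliser of $x_1,\dots,x_t$, and put
$$h_t=\mathbb E\log|G^{(t)}:G^{(t+1)}|\in[0,\log n].$$
The triple $(x_{t+1},x_{t+2},x_{t+3})$ is uniform and independent of $G^{(t)}$. Therefore
$$\mathbb E\,\delta(G^{(t)})=3h_t-(h_t+h_{t+1}+h_{t+2}).$$
Summing over $0\le t<T$ gives
$$\sum_{t<T}\mathbb E\,\delta(G^{(t)})=2h_0+h_1-2h_T-h_{T+1}\le3\log n.$$
Take $T=1+\lfloor3(\log n)/\gamma\rfloor$. If $|G|>n^T$, then $|G^{(t)}|>n$ for every $t<T$ and every choice of the points. The sum is then at least $T\gamma>3\log n$, a contradiction. ∎

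Suppose now that $H$ is a group of automorphisms of a graph $\Gamma$. Let $\Pi$ be the average of the permutation matrices of $H$. Thus $\Pi_{xy}=1/q_y$ if $x\in O_y$, and $\Pi_{xy}=0$ otherwise. The matrix $\Pi$ is a symmetric idempotent that commutes with $A$. Put $D=A\Pi$, so that
$$D_{xy}=\frac{|\Gamma(x)\cap O_y|}{q_y}=\frac{|\Gamma(y)\cap O_x|}{q_x}.$$
This is the edge density between $O_x$ and $O_y$. For every union of orbits $R$,
$$\sum_{x\in R}D_{xy}=|\Gamma(y)\cap R|.\tag{6}$$

We also need the following observation. If $y$ is the only neighbour of $x$ in $O_y$, then $H_x\le H_y$. Hence, if any two distinct vertices have at most $\nu$ common neighbours, then
$$\#\{x\in\Gamma(y):H_x\not\le H_y\}\le(q_y-1)\nu.\tag{7}$$

## 5. Graphs with few common neighbours

The next proposition will cover symmetric designs and strongly regular graphs with $\lambda\le2\mu$.

**Proposition 5.** *Let $\Gamma$ be a $k$-regular graph on $n$ vertices in which any two distinct vertices have at most $\nu$ common neighbours, where*
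$$1\le\nu\le\min\{3k/4,\ 4k^2/n\}.$$
*If $N\le\mathrm{Aut}(\Gamma)$ is nilpotent and has minimal degree at least $n/8$, then $|N|\le n^{O(\log n)}$.*

*Proof.* Let $1\ne H\le N$. Call an ordered pair $(x,z)$ *dependent* if $H_xH_z\ne H$. We show that there are $\Omega(n^2)$ dependent pairs. Then $\delta(H)=\Omega(1)$ by (4) and (5), and Lemma 4 completes the proof.

At least $n/8$ vertices $y$ have $q_y\ge2$. So one of the following two cases holds.

*Case 1: at least $n/16$ vertices $y$ have $q_y\ge2$ and $q_y\nu\le k/2$.*

For such a $y$, (7) shows that at least $k/2+1$ neighbours $x$ satisfy $H_x\le H_y$. Since $H_y\ne H$, any two of these neighbours form a dependent pair. So $\Gamma(y)$ contains at least $k^2/4$ dependent pairs of distinct vertices. Each such pair arises from at most $\nu$ vertices $y$. The number of dependent pairs is therefore at least
$$\frac n{16}\cdot\frac{k^2}{4\nu}\ge\frac{n^2}{256}.$$

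*Case 2: at least $n/16$ vertices $y$ have $q_y\ge2$ and $q_y\nu>k/2$.*

For such a $y$ we have $\sum_xD_{xy}=k$ and
$$\sum_xD_{xy}^2=\frac1{q_y^2}\sum_{y',y''\in O_y}|\Gamma(y')\cap\Gamma(y'')|\le\frac k{q_y}+\Big(1-\frac1{q_y}\Big)\nu.$$
The right-hand side is at most $3\nu$. It is also at most $(k+\nu)/2\le7k/8$. Let $R_y=\{x:0<D_{xy}<1\}$. By the Cauchy–Schwarz inequality,
$$\frac k8\le\sum_xD_{xy}(1-D_{xy})\le\sum_{x\in R_y}D_{xy}\le\sqrt{3\nu|R_y|}.$$
Hence $|R_y|\ge k^2/(192\nu)\ge n/768$.

A vertex $x\in R_y$ is adjacent to some but not all vertices of $O_y$. So $H_x$ is not transitive on $O_y$, and $(x,y)$ is dependent. Again there are $\Omega(n^2)$ dependent pairs. ∎

## 6. The intermediate range

When $\lambda$ is much larger than $\mu$, the preceding counts fail. We use triples instead of pairs, and prove a stronger bound for abelian groups.

**Proposition 6.** *Let $\Gamma$ be a non-trivial, non-graphic strongly regular graph with $\lambda>2\mu$ and $r\le20s\mu$. Then every abelian subgroup of $\mathrm{Aut}(\Gamma)$ has order at most $n^{O(1)}$, and every nilpotent subgroup has order at most $n^{O(\log n)}$.*

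Throughout this section, $\Gamma$ is as in the proposition. We may assume that $n$ is larger than any given absolute constant.

### 6.1. Parameters

By (1) we have $r>s+\mu$, and so
$$\lambda<2r,\qquad rs\le k\le2rs,\qquad\mu\le k^2/n.\tag{8}$$
Since $A$ has trace zero, the multiplicity $f$ of $r$ is at most $ns/r$. The absolute bound gives $n\le2f^2$, so
$$r^2\le2ns^2\le8r^2s^4/\mu.$$
Thus $\mu\le8s^4$. Using $r\le20s\mu$, we obtain
$$n\le4r^2s^2/\mu\le1600s^4\mu\le12800s^8.\tag{9}$$
In particular $s\to\infty$ as $n\to\infty$, and $s<r\le k/s=o(k)$.

### 6.2. Two lemmas on abelian groups

Let $H\le\mathrm{Aut}(\Gamma)$ be abelian. We use the notation of Section 4 and write $\Delta=\Delta_H$. Vertices in the same orbit have the same stabiliser, so the defect of a tuple depends only on the orbits of its entries.

**Lemma 7.** *For all vertices $x,z,w,y$,*
$$\Delta(x,z,w)\ge\frac{\Delta(x,y)\,\Delta(z,y)\,\Delta(w,y)}{q_y}.$$
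*If $x$ and $y$ are adjacent, then $\Delta(x,y)\ge1/D_{xy}$.*

*Proof.* Let $W_x$ be the group of characters of $H$ that are trivial on $H_x$. Then $|W_x|=q_x$ and $\Delta(x,y)=|W_x\cap W_y|$. The image of the multiplication map $W_x\times W_z\times W_w\to\widehat H$ is the annihilator of $H_x\cap H_z\cap H_w$. So the kernel of this map has order $\Delta(x,z,w)$.

Restrict the map to $(W_x\cap W_y)\times(W_z\cap W_y)\times(W_w\cap W_y)$. The image now lies in $W_y$, and this gives the first inequality. The second follows from (4), since $y^{H_x}\subseteq\Gamma(x)\cap O_y$. ∎

The matrix $M=A+sI$ is positive semidefinite. Put
$$P=M\Pi=D+s\Pi.$$
Then $P$ is symmetric, $P_{xy}$ depends only on $O_x$ and $O_y$, and $P_{xy}\ge D_{xy}\ge0$. By (1) we have $AM=rM+\mu J$. Hence
$$AP=rP+\mu J,\qquad P^2=(r+s)P+\mu J,\qquad D^2=AP-sD.\tag{10}$$

**Lemma 8.** *Let $x$ and $y$ be adjacent, with $q_x\ge q_y$. Then*
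$$P_{yy}\le2s\,\frac{\Delta(x,y)}{q_y}+2P_{xy}.$$

*Proof.* Put $X=x^{H_y}$ and $Y=y^{H_x}$. By (4),
$$|X|=\frac{q_x}{\Delta(x,y)}\ge\frac{q_y}{\Delta(x,y)}=|Y|.$$
If $g\in H_y$ and $h\in H_x$, then $gh=hg$ maps the edge $(x,y)$ to $(x^g,y^h)$. So every vertex of $X$ is adjacent to every vertex of $Y$. In particular $X$ and $Y$ are disjoint.

Let $a$, $b$ and $c$ be the uniform probability vectors on $X$, $Y$ and $O_y$, respectively. Then
$$a^{\mathsf T}Ma\le1+\frac s{|X|},\qquad b^{\mathsf T}Mb\le1+\frac s{|Y|},\qquad a^{\mathsf T}Mb=1.$$
The vector $Mc$ is column $y$ of $P$, so it is constant on orbits. Hence
$$a^{\mathsf T}Mc=P_{xy},\qquad b^{\mathsf T}Mc=c^{\mathsf T}Mc=P_{yy}.$$
It follows that
$$0\le(a-b+c)^{\mathsf T}M(a-b+c)\le\frac s{|X|}+\frac s{|Y|}+2P_{xy}-P_{yy},$$
which proves the lemma. ∎

### 6.3. Many triples have large defect

**Lemma 9.** *If $H\le\mathrm{Aut}(\Gamma)$ is abelian and $|H|>n$, then $\Omega(n^3)$ triples $(x,z,w)$ satisfy $\Delta(x,z,w)=\Omega(s)$.*

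*Proof.* **Step 1: more than $n/10$ vertices $y$ have $q_y>s/1000$.**

Suppose not. Then $S=\{y:q_y\le s/1000\}$ has size at least $9n/10$. By (7) and (8), each $y\in S$ has at most $k/500$ neighbours $x$ with $H_x\not\le H_y$. So at most $k|S|/250$ ordered pairs of adjacent vertices in $S$ have different stabilisers.

Partition $S$ into classes $S_1,S_2,\dots$ according to the stabiliser, with $S_1$ a largest class. For every $T\subseteq V$, the eigenvalues of $A$ give
$$\frac{k|T|^2}n-s|T|\le\mathbf 1_T^{\mathsf T}A\mathbf 1_T\le\frac{k|T|^2}n+r|T|.$$
Apply the lower bound to $S$ and the upper bound to each $S_i$. We obtain
$$\frac{k|S|^2}n-s|S|\le\frac{k|S_1||S|}n+r|S|+\frac{k|S|}{250}.$$
Hence
$$\frac{|S_1|}n\ge\frac9{10}-\frac1{250}-\frac{r+s}k>\frac78.$$
By (Q1), the common stabiliser of the vertices of $S_1$ is trivial. So $|H|\le n$, a contradiction.

**Step 2: light neighbours.**

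List the vertices in non-increasing order of $q_y$. Let $U$ consist of the first $\lfloor n/20\rfloor$ vertices, and $L_0$ of the next $\lfloor n/20\rfloor$. We have
$$\sum_y\Big(|\Gamma(y)\cap U|-\frac{k|U|}n\Big)^2\le r^2n=o(k^2n).$$
So all but $o(n)$ vertices have at least $k/25$ neighbours in $U$. Let $L$ be the set of vertices of $L_0$ with this property. Then $|L|\ge n/25$, and $q_x\ge q_y>s/1000$ for all $x\in U$ and $y\in L$. In particular,
$$P_{xy}\le1+s/q_y\le1001\qquad(x\in V,\ y\in L).\tag{11}$$

For $y\in L$, let $\theta_y$ be the average of $P_{xy}$ over $x\in\Gamma(y)$. By (8), (10) and (11),
$$0<\theta_y=\frac{rP_{yy}+\mu}k\le\frac{1002}s.\tag{12}$$
Call a neighbour $x$ of $y$ *light* if $P_{xy}\le50\theta_y$. At most $k/50$ neighbours of $y$ are not light, so $y$ has at least $k/50$ light neighbours in $U$. By Lemma 7,
$$\Delta(x,y)\ge\frac1{50\theta_y}\qquad\text{for every light neighbour }x\text{ of }y.\tag{13}$$

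We now distinguish two cases, according to which term dominates in the numerator of (12).

**Step 3: suppose that $rP_{yy}\le\mu$ for at least half of the vertices $y\in L$.**

For such a $y$ we have $\theta_y\le2\mu/k$. Let $R_y$ be the union of the orbits of the light neighbours of $y$. Every $x\in R_y$ satisfies $D_{xy}\le50\theta_y\le100\mu/k$. On the other hand, (6) gives
$$\sum_{x\in R_y}D_{xy}=|\Gamma(y)\cap R_y|\ge k/2.$$
So $|R_y|\ge k^2/(200\mu)\ge n/200$.

By (12) and (13), $\Delta(x,y)=\Omega(s)$ for all $x\in R_y$. Thus $\Omega(n^2)$ pairs have defect $\Omega(s)$, and the lemma follows from (4).

**Step 4: suppose that $L'=\{y\in L:rP_{yy}>\mu\}$ contains at least half of $L$.**

For $y\in L'$ we have $\theta_y\le2rP_{yy}/k\le2P_{yy}/s$. Let $x\in U$ be a light neighbour of $y$. By Lemma 8,
$$\frac{s\theta_y}2\le P_{yy}\le2s\,\frac{\Delta(x,y)}{q_y}+100\theta_y.$$
We may assume $s\ge400$, and then $\Delta(x,y)/q_y\ge\theta_y/8$. Let $z$ and $w$ be any light neighbours of $y$. By Lemma 7, (13) and (12),
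$$\Delta(x,z,w)\ge\frac{\theta_y}8\cdot\frac1{(50\theta_y)^2}=\frac1{20000\,\theta_y}\ge10^{-8}s.$$

Let $\mathcal B$ be the set of all triples in $V^3$ with defect at least $10^{-8}s$. We have shown that $|\mathcal B\cap\Gamma(y)^3|\ge(k/50)^3$ for every $y\in L'$. It remains to deduce that $|\mathcal B|=\Omega(n^3)$.

Define
$$\Phi(x,z,w)=\sum_{y\in L'}D_{xy}D_{zy}D_{wy}.$$
The set $\mathcal B$ is a disjoint union of products of three orbits. So (6) gives
$$\sum_{\mathcal B}\Phi=\sum_{y\in L'}|\mathcal B\cap\Gamma(y)^3|=\Omega(nk^3).\tag{14}$$

By (10), we have $0\le(D^2)_{yy'}\le rP_{yy'}+\mu$. By (10) and (11), every $y\in L'$ satisfies
$$\sum_{y'\in V}P_{yy'}^3\le1001\,(P^2)_{yy}=1001\big((r+s)P_{yy}+\mu\big)=O(r).$$
Therefore
$$\sum_{V^3}\Phi^2=\sum_{y,y'\in L'}\big((D^2)_{yy'}\big)^3\le4\sum_{y,y'\in L'}\big(r^3P_{yy'}^3+\mu^3\big)=O(nr^4+n^2\mu^3).$$
The hypothesis $r\le20s\mu$ gives $r^4\le400r^2s^2\mu^2\le400k^2\mu^2$. Since $\mu\le k^2/n$, we conclude that
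$$\sum_{V^3}\Phi^2=O(k^6/n).\tag{15}$$
By (14), (15) and the Cauchy–Schwarz inequality,
$$|\mathcal B|\ge\frac{\big(\sum_{\mathcal B}\Phi\big)^2}{\sum_{V^3}\Phi^2}=\Omega(n^3).$$
This proves the lemma. ∎

*Proof of Proposition 6.* Defects are always at least 1. So by Lemma 9 and (9), every abelian $H\le\mathrm{Aut}(\Gamma)$ with $|H|>n$ has $\delta(H)=\Omega(\log n)$. By Lemma 4, every abelian subgroup has order at most $n^{O(1)}$.

Now let $N\le\mathrm{Aut}(\Gamma)$ be nilpotent, and let $Z$ be maximal among its abelian normal subgroups. Then $Z$ is its own centraliser in $N$. Since $Z$ is generated by at most $\log|Z|$ elements,
$$|N|\le|Z|\,|\mathrm{Aut}(Z)|\le|Z|^{1+\log|Z|}\le n^{O(\log n)}.\qquad∎$$

## 7. The geometric range

**Proposition 10.** *Let $\Gamma$ be a non-trivial, non-graphic strongly regular graph with $r>20s\mu$. Then $|\mathrm{Aut}(\Gamma)|\le n^{O(\log n)}$.*

Koolen, Lv, Markowsky and Park [11] proved, with a better constant than 20, that such a graph comes from a net or a Steiner design. For completeness we give a short proof of the version we need. Like theirs, it starts from Metsch's theorem and the incidence matrix of the lines.

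*Proof.* Since $\lambda>\mu$, the number $s\ge2$ is an integer. We apply (Q5) with $\sigma=2s$. Its hypotheses hold because
$$(2s+1)\big(\lambda+1-s(\mu-1)\big)>0.95(2s+1)r>k,\qquad\lambda+1>0.95r>4s\mu.$$
So every edge lies in exactly one line, and each vertex $y$ lies on $d_y\le2s$ lines. Every line has at least $r-2s\mu>0.9r$ vertices. The set of lines is invariant under $\mathrm{Aut}(\Gamma)$.

The orthogonal projection onto the $(-s)$-eigenspace of $A$ is
$$E=\frac1{r+s}\Big(rI-A+\frac{k-r}nJ\Big).$$
Put $K=1+k/s$. For a clique $\ell$, (1) gives
$$\mathbf 1_\ell^{\mathsf T}E\mathbf 1_\ell=\frac{(r+1)|\ell|}{r+s}\Big(1-\frac{|\ell|}K\Big).$$
This is Delsarte's bound: $|\ell|\le K$, with equality if and only if $E\mathbf 1_\ell=0$. If equality holds, every vertex outside $\ell$ has exactly $(k-r)K/n=\mu/s$ neighbours in $\ell$.

Call a line *short* if it has fewer than $K$ vertices. The lines through $y$ partition $\Gamma(y)$. So $d_y\ge s$, with equality if and only if $y$ lies on no short line. Let $B=\{y:d_y>s\}$. Every short line is contained in $B$, so the number of short lines is at most $2s|B|/(0.9r)\le|B|/9$.

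We have $\sum_\ell\mathbf 1_\ell\mathbf 1_\ell^{\mathsf T}=A+\mathrm{diag}(d_y)$, where the sum is over all lines. Multiplying by $E$ on both sides gives
$$\sum_{\ell\text{ short}}(E\mathbf 1_\ell)(E\mathbf 1_\ell)^{\mathsf T}=E\,\mathrm{diag}(d_y-s)\,E.$$
The left side has rank at most $|B|/9$. The right side has the same rank as the principal submatrix of $E$ indexed by $B$. That submatrix has its eigenvalues in $[0,1]$ and its diagonal entries at least $r/(r+s)\ge1/2$, so its rank is at least $|B|/2$. Hence $B$ is empty.

The vertices and lines therefore form a partial geometry with $K$ points on each line, $s$ lines through each point, and $\alpha=\mu/s\in\{1,\dots,s\}$. If $\alpha\le s-2$, then (Q6) gives $r<K-1<2s^2\alpha=2s\mu$, a contradiction. So $\alpha\in\{s-1,s\}$. If $s=2$, then $\Gamma$ is the line graph of $K_{m,m}$ or $K_m$ for some $m$, which is excluded. So $s\ge3$.

If $\alpha=s$, the dual geometry is a Steiner 2-design with $n$ blocks of size $s$. The group $\mathrm{Aut}(\Gamma)$ acts faithfully on it, and (Q7) applies.

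If $\alpha=s-1$, the geometry is a net of order $K$ with $s$ parallel classes, and we use Miller's argument [15]. The subgroup fixing one vertex and each of three parallel classes has index at most $ns^3$. It embeds in the automorphism group of the loop of order $K$ that coordinatises these three classes. A proper subloop of a finite loop has at most half its order, so this loop is generated by at most $\log K$ elements. Thus $|\mathrm{Aut}(\Gamma)|\le ns^3K^{\log K}$. ∎

## 8. Proofs of the main theorems

*Proof of Theorem 1.* We may assume that $n\ge29$ and, after passing to the complement if necessary, that $k\le(n-1)/2$. By Proposition 10 we may also assume that $r\le20s\mu$.

By (Q1) and Proposition 3, it suffices to show that every nilpotent subgroup of $\mathrm{Aut}(\Gamma)$ has order at most $n^{O(\log n)}$. If $\lambda>2\mu$, this is Proposition 6.

Suppose that $\lambda\le2\mu$, and put $\nu=\max\{\lambda,\mu\}\ge1$. We check the hypotheses of Proposition 5. First,
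$$\nu\le2\mu=\frac{2k(k-\lambda-1)}{n-k-1}\le\frac{4k(k-1)}{n-1}\le\frac{4k^2}n.$$

Second, following Babai, consider the size of the symmetric difference $\Gamma(u)\,\triangle\,\Gamma(v)$ for $u\ne v$. It equals $2(k-\lambda)$ for adjacent pairs and $2(k-\mu)$ for non-adjacent pairs. Its average over all pairs is $2k(n-k)/(n-1)\ge k$. It satisfies the triangle inequality, and both $\Gamma$ and its complement have diameter 2. So each of the two values is at most twice the other, and both are at least $k/2$. This gives $\nu\le3k/4$.

Proposition 5 now completes the proof. ∎

*Proof of Theorem 2.* Passing to the complementary design if necessary, assume that $k\le v/2$. The incidence graph is $k$-regular on $n=2v$ vertices. Any two distinct vertices have at most $\lambda$ common neighbours, and
$$1\le\lambda=\frac{k(k-1)}{v-1}\le\frac{k^2}v\le\min\{k/2,\ 2k^2/n\}.$$
By a theorem of Feit [9], a non-identity automorphism of the design fixes at most half of the points and, dually, at most half of the blocks. So the automorphism group of the design has minimal degree at least $n/2$ on the incidence graph. Propositions 3 and 5 give the result. ∎

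## References

1. W. H. Allen, *Strongly regular graphs of rank four*, arXiv preprint, 2025.
2. L. Babai, On the complexity of canonical labeling of strongly regular graphs, *SIAM J. Comput.* 9 (1980), 212–216.
3. L. Babai, On the automorphism groups of strongly regular graphs I, *Proc. ITCS 2014*, 359–368; II, *J. Algebra* 421 (2015), 560–578.
4. L. Babai and J. Wilmes, Quasipolynomial-time canonical form for Steiner designs, *Proc. STOC 2013*.
5. A. E. Brouwer and H. Van Maldeghem, *Strongly Regular Graphs*, Cambridge University Press, 2022.
6. P. J. Cameron, Finite permutation groups and finite simple groups, *Bull. London Math. Soc.* 13 (1981), 1–22.
7. X. Chen, X. Sun and S.-H. Teng, Multi-stage design for quasipolynomial-time isomorphism testing of Steiner 2-systems, *Proc. STOC 2013*.
8. J. D. Dixon and B. Mortimer, *Permutation Groups*, Springer, 1996.
9. W. Feit, Automorphisms of symmetric balanced incomplete block designs, *Math. Z.* 118 (1970), 40–49.
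10. B. Kivva, *On the automorphism groups of rank-4 primitive coherent configurations*, arXiv:2110.13861.
11. J. H. Koolen, C. Lv, G. Markowsky and J. Park, *An improved bound for strongly regular graphs with smallest eigenvalue $-m$*, arXiv:2506.04964.
12. O. Manz and T. R. Wolf, *Representations of Solvable Groups*, Cambridge University Press, 1993.
13. A. Maróti, On the orders of primitive groups, *J. Algebra* 258 (2002), 631–640.
14. K. Metsch, Improvement of Bruck's completion theorem, *Des. Codes Cryptogr.* 1 (1991), 99–116.
15. G. L. Miller, On the $n^{\log n}$ isomorphism technique, *Proc. STOC 1978*.
16. A. Neumaier, Strongly regular graphs with smallest eigenvalue $-m$, *Arch. Math.* 33 (1979), 392–400.
17. P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, *Proc. SODA 2012*.
18. D. A. Spielman, Faster isomorphism testing of strongly regular graphs, *Proc. STOC 1996*.
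19. X. Sun and J. Wilmes, *Structure and automorphisms of primitive coherent configurations*, arXiv:1510.02195.
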